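# Ageing of Glauber dynamics in the SK model just below the critical temperature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that heat-bath Glauber dynamics of the Ising Sherrington–Kirkpatrick model ages in the near-critical part of its spin glass phase. The system starts in equilibrium at inverse temperature $1-a\varepsilon$ and is cooled through the transition in a time of order $\varepsilon^{-2}$. For almost every environment we determine the scaling limits of its correlation and response functions, as first the volume diverges and then $\varepsilon\downarrow0$. If the inverse temperature is eventually held at $1+\varepsilon$, the correlation develops a plateau of height $\varepsilon$. It leaves this plateau on the time scale of the age $s$, according to $C(\theta s,s)\approx\varepsilon\,(2\sqrt\theta/(1+\theta))^{3/2}$.

## 1. Introduction and main results

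A spin glass cooled below its transition temperature keeps slowing down: the older it is, the longer it takes to forget its present configuration. For the Sherrington–Kirkpatrick (SK) model this *ageing* was described at the physical level of rigour by Cugliandolo and Kurchan [CK]. Proving it has long been a guiding problem; see [BA].

The rigorous theory has advanced by simplifying either the dynamics or the model. The first approach uses the random hopping dynamics, whose jump chain ignores the energy landscape. Ageing was proved for it in $p$-spin models with $p\ge3$ [BBC, BG]. The SK model itself was reached, on sub-exponential time scales, by Ben Arous and Gün [BAG] and by Bovier, Gayrard and Švejda [BGS]. The second approach keeps a dynamics that feels the landscape. It has succeeded for Metropolis dynamics of the Random Energy Model [CW, Ga], where the energies are independent. It has also succeeded for the spherical SK model [CD, BDG], where the dynamics can be diagonalized.

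For Glauber dynamics of the Ising SK model, the closest rigorous results are recent preprints. They give a volume-independent spectral gap for $\beta<1$ [O1]. At $\beta=1$ they give the limit of the correlation function after a quench, on the time scale $n^{2/3}$, and show that it relaxes to the stationary one [O2]. For $\beta>1$ there are bounds on mixing times [Se, O3], but these do not describe the correlations of a cooled system.

Here we keep both the model and the dynamics. We follow the system through the transition and compute its two-time functions on the other side. To our knowledge this is the first proof of ageing for heat-bath dynamics in the spin glass phase of the Ising SK model.

### 1.1. Glauber dynamics in a random environment

Let $J$ be a symmetric $n\times n$ matrix with zero diagonal and independent $N(0,1/n)$ entries above it. For $\sigma\in\{-1,1\}^n$ put $H_n(\sigma)=\sum_{i<j}J_{ij}\sigma_i\sigma_j$. The Gibbs measure is proportional to $e^{\beta H_n}$, and the critical point is $\beta=1$.

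A *protocol* is a Lipschitz function $\beta:[0,\infty)\to[\frac12,2]$ with $\beta_0=\beta(0)\le1$. We draw $\sigma(0)$ from the Gibbs measure at $\beta_0$ and run the process with generator
$$L_tF=\sum_i(\tanh h_i-\sigma_i)\,\partial_iF,\qquad h_i=\beta(t)(J\sigma)_i,$$
where $\partial_iF=\frac12(F|_{\sigma_i=1}-F|_{\sigma_i=-1})$. Write $P_{s,t}$ for its transition operators and $E_J$ for expectation given $J$. The correlation and response functions are
$$C_n(t,s)=\frac1n\sum_iE_J\,\sigma_i(t)\sigma_i(s),\qquad R_n(t,s)=\frac1n\sum_iE_J\big[\operatorname{sech}^2h_i(s)\,(\partial_iP_{s,t}\sigma_i)(\sigma(s))\big].$$

Their limits are described by a *single-spin process* [SZ, EO]. Given a covariance $C$ with $C(t,t)=1$ and a function $R(t,s)$, $s\le t$, put
$$K(t,s)=R(t,s)\beta(s),\qquad\mu(t)=C(t,0).$$
Let $\eta$ be a centred Gaussian process with covariance $C$. The spin starts at $\sigma(0)=1$ and is replaced at rate one by a spin with mean $\tanh h(t)$, where
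$$h(t)=\beta(t)\Big(\eta(t)+\beta_0\mu(t)+\int_0^tK(t,s)\sigma(s)\,ds\Big).\tag{1.1}$$
The pair $(C,R)$ is *self-consistent* if $C(t,s)=E\sigma(t)\sigma(s)$, and adding a function $f$ to $h$ changes $E\sigma(t)$ to first order by $\int_0^tR(t,s)f(s)ds$.

**Proposition 1.1.** *Every protocol has a unique continuous self-consistent pair $(C,R)$. Almost surely, $C_n\to C$ and $R_n\to R$ locally uniformly.*

Related limit theorems appear in [Gr, DGPZ]. We prove the version we need in the Appendix. Our subject is the behaviour of $(C,R)$ at long times.

### 1.2. Main theorem

We begin with an abstract criterion. Let $c$ be completely monotone, with $c(0)=1$, $k=-c'$ bounded, and
$$c(t)\sim\sqrt{\kappa/(\pi t)}\quad(t\to\infty)\tag{1.2}$$
for some $\kappa\in(0,\infty)$. Let $b:[0,\infty)\to\mathbb R$ be bounded and Lipschitz, with $a=-b(0)\ge0$. Set
$$T=\kappa\varepsilon^{-2},\qquad\beta(t)=1+\varepsilon\,b(t/T).\tag{1.3}$$
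For each small $\varepsilon\ge0$ let two continuous functions be given: a symmetric Lipschitz function $C=C^\varepsilon$ with $C(t,t)=1$, and $K=K^\varepsilon$, defined for $0\le s\le t$. For $\varepsilon=0$ we take $T=\infty$, $C=c(|t-s|)$ and $K=k(t-s)$.

We regard $K$ as a Volterra operator. With $\mu=C(\cdot,0)$, define $G,\nu,\Gamma$ by
$$K=G(1+K^2),\qquad\mu=\beta_0K\mu+\nu,\qquad C=KCK^{\mathsf T}+\mu\otimes\mu+\Gamma.\tag{1.4}$$
For $s<t$ let $V(t,s)=\partial_sC(t,s)-K(t,s)/\beta(s)$. This measures the failure of the fluctuation–dissipation relation.

Throughout, $\tau=t-s$ and $\langle\tau\rangle=1+|\tau|$. Given $A,\Theta<\infty$, call a time $t_*\le\Theta T$ *admissible* if
$$|C(t,s)|\le A\langle\tau\rangle^{-1/2},\qquad|K(t,s)|\le A\langle\tau\rangle^{-3/2}\qquad(0\le s\le t\le t_*).$$
The following conditions are required for all $A,\Theta$. In (2) and (3), $\varepsilon$ is sufficiently small, $t_*$ is any admissible time, and $A'$ does not depend on $\varepsilon$ or $t_*$.

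**Condition (1).** For every $\tau_0$, as $\varepsilon\to0$, we have $C(t,s)-c(\tau)\to0$ and $K(t,s)-k(\tau)\to0$ uniformly in $t\le\Theta T$ and $0\le\tau\le\tau_0$.

**Condition (2).** Up to time $t_*$, and including the case $\varepsilon=0$,
$$|G(t,s)|\le A'\langle\tau\rangle^{-13/6},\qquad|\Gamma(t,s)|\le A'\langle\tau\rangle^{-3/2},\qquad|\nu(t)|\le A'\langle t\rangle^{-3/2}.$$

**Condition (3).** Put $\|f\|_*^2=\iint|f(t)f(t')|\,|t-t'|^{-1/2}dt\,dt'$. For bounded $w$ supported in $\{0<s<t<t_*\}$,
$$\Big|\iint wV\Big|\le A'\varepsilon^{3/2}\Big(\int\|w(\cdot,s)\|_*^2\,ds\Big)^{1/2}+A'\varepsilon^3\sup_s\|w(\cdot,s)\|_{L^1}.$$

To describe the limit, put
$$m_a(x)=\frac1\pi\int_0^\infty\frac{\sqrt u\,e^{-ux}}{u+a^2}\,du,\qquad r(x)=\frac{x^{-3/2}}{2\sqrt\pi}.$$
Thus $m_0(x)=(\pi x)^{-1/2}$, $m_0'=-r$ and $m_0*m_0=1$. Let $Y$ be the unique continuous solution of the linear Volterra equation
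$$Y=\sqrt2\;m_0*\big(m_a(2\,\cdot)-bY\big).\tag{1.5}$$
The Laplace transform of $m_a$ is $(\sqrt p+a)^{-1}$. So, for any $M\ge0$, (1.5) is equivalent to
$$Y=2m_M(2\,\cdot)*\big(m_a(2\,\cdot)+(M-b)Y\big).\tag{1.6}$$
Iterating this with $M\ge\sup b$ shows that $Y>0$. For $0<y<x$ define
$$\mathcal C(x,y)=\frac{m_a(x+y)+2\int_0^yr(x+y-2v)Y(v)\,dv}{\sqrt{Y(x)Y(y)}},\qquad\mathcal R(x,y)=r(x-y)\sqrt{\frac{Y(y)}{Y(x)}}.\tag{1.7}$$

**Theorem 1.2.** *Under Conditions (1)–(3), locally uniformly in $0<y<x$,*
$$\varepsilon^{-1}C^\varepsilon(xT,yT)\to\mathcal C(x,y),\qquad\varepsilon^{-1}TK^\varepsilon(xT,yT)\to\mathcal R(x,y)\qquad(\varepsilon\downarrow0).$$

*Remark.* We do not assume that $\Theta T$ is admissible. This is established in the proof.

### 1.3. Application to the SK model

The unit of time is fixed by the critical equilibrium dynamics.

**Proposition 1.3.** *For $\beta\equiv1$ we have $C(t,s)=c(\tau)$ and $R(t,s)=-c'(\tau)$. The function $c$ is completely monotone and satisfies (1.2) for some $\kappa\in(0,\infty)$.*

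This decay is a classical prediction. Szamel's numerical solution [Sz] gives $\kappa\approx2.9$.

**Theorem 1.4.** *Let $b$ be bounded and Lipschitz with $b(0)=-a\le0$, and run Glauber dynamics with the protocol (1.3). Then, locally uniformly in $0<y<x$,*
$$\lim_{\varepsilon\downarrow0}\lim_{n\to\infty}\varepsilon^{-1}C_n(xT,yT)=\mathcal C(x,y),\qquad\lim_{\varepsilon\downarrow0}\lim_{n\to\infty}\varepsilon^{-1}TR_n(xT,yT)=\mathcal R(x,y).$$
*The inner limits hold almost surely.*

Now stop cooling and let the system wait.

**Theorem 1.5 (Ageing).** *Suppose in addition that $a>0$, $b\le1$, and $b(x)=1$ for all large $x$. Then, for every $\theta>1$,*
$$\lim_{y\to\infty}\lim_{\varepsilon\downarrow0}\lim_{n\to\infty}\varepsilon^{-1}C_n(\theta yT,yT)=\Big(\frac{2\sqrt\theta}{1+\theta}\Big)^{3/2}.\tag{1.8}$$
*Moreover, for $z>0$,*
$$\lim_{y\to\infty}\mathcal C(y+z,y)=1+\frac1{\sqrt{\pi z}},\qquad\lim_{x\to\infty}\mathcal C(x,y)=0,\qquad\lim_{y\to\infty}y^{3/2}\mathcal R(\theta y,y)=\theta^{3/4}r(\theta-1).\tag{1.9}$$
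*If instead $a>0$, $b\le0$, and $b(x)=0$ for all large $x$, so that cooling stops at the critical point, then*
$$\lim_{y\to\infty}\sqrt y\;\mathcal C(\theta y,y)=\frac{2\theta^{1/4}}{(1+\theta)\sqrt{\pi(\theta-1)}}.\tag{1.10}$$

By (1.9), an old system at $\beta=1+\varepsilon$ first relaxes to a plateau of height $\varepsilon$, the predicted Edwards–Anderson parameter to leading order. By (1.8), it leaves the plateau after a time proportional to its age. The function in (1.8) is the one found for the spherical model in [CD]. That the two models share their critical off-equilibrium exponents was argued in [CPR].

*Remark.* The order of limits matters. For any prescribed accuracy, (1.8) describes every fixed $\beta>1$ close enough to $1$, over a range of ages whose endpoints have an arbitrarily large ratio. We prove nothing about infinite age at fixed $\beta$, where [CK] predicts further time scales. Nor do we treat a sudden quench from infinite temperature.

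Two arguments verify the conditions. First, an entropy balance shows that cooling dissipates only $O(\varepsilon^3)$ per spin. We turn this into Condition (3) by refining an idea of Cugliandolo, Dean and Kurchan [CDK]. Second, we represent $K$ exactly as a sum over self-interacting paths in time, in the spirit of [BFS]. This gives Condition (2), although the interaction is not small. In equilibrium, the kernel $G$ and a heuristic argument for its fast decay appear in [Sz].

Section 2 proves Theorem 1.2. Section 3 treats the SK model, using the finite-volume estimates of the Appendix.

## 2. Proof of the main theorem

Fix $\Theta$ and a large $A$, to be chosen at the end. Constants implicit in $\lesssim$ may depend on $A,\Theta,b,c$, but not on $\varepsilon$ or $t_*$. Terms $o(1)$ are uniform in times up to $t_*$.

### 2.1. Preliminaries

For a Volterra kernel $X$ put
$$\|X\|=\int_0^\infty\sup_t|X(t,t-\tau)|\,d\tau,\qquad|X|_\infty=\sup|X|.$$
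After adjoining the identity, $\|\cdot\|$ is a Banach algebra norm. Both $|XX'|_\infty$ and $|X'X|_\infty$ are at most $|X|_\infty\|X'\|$. Functions of $\tau$ are identified with convolution kernels, and a hat denotes the Laplace transform. Write $\mathsf e(\tau)=e^{-\tau}$, and let $I$ be the kernel identically equal to one. Then $(1+I)(1-\mathsf e)=1$.

We use the Paley–Wiener theorem [GLS, Chapter 2]: if $f\in L^1(\mathbb R_+)$ and $1+\hat f$ has no zero in $\operatorname{Re}p\ge0$, then $\|(1+f)^{-1}\|<\infty$. In that case inversion is continuous near $1+f$ in our algebra.

Since $k$ is a probability density, $|\hat k(p)|<1$ for $\operatorname{Re}p\ge0$, $p\ne0$. Also $1-\hat k=p\hat c\sim\sqrt{\kappa p}$ as $p\downarrow0$. Hence $1+k*k$ is invertible. Let $g,\Gamma_0,\nu_0$ denote $G,\Gamma,\nu$ at $\varepsilon=0$. Then
$$1-\lambda\hat g=\frac{1-\lambda\hat k+\hat k^2}{1+\hat k^2}.\tag{2.1}$$
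For $\lambda\in[-2,2]$ and $\operatorname{Re}p\ge0$, this vanishes only when $\lambda=2$ and $p=0$.

Convexity of $c$ gives $k\lesssim\langle\tau\rangle^{-3/2}$. So Condition (2) applies to $g,\Gamma_0,\nu_0$ at all times, with a constant independent of $A$. Up to any admissible time, Condition (1) and dominated convergence give
$$\|K-k\|+|K-k|_\infty+|C-c|_\infty=o(1).\tag{2.2}$$
By (1.4), therefore,
$$|G-g|_\infty+|\Gamma-\Gamma_0|_\infty+|\nu-\nu_0|_\infty=o(1).\tag{2.3}$$

### 2.2. The resolvent of $G$

We know the total mass of $G$ only up to $o(1)$, whereas an error of order $1/T$ matters. We remove this unknown by a conjugation.

Extend $G$ by $G(t,s)=g(\tau)$ for $s<0$. Let $\varphi$ be the continuous solution of
$$\varphi=2G\varphi,\qquad\varphi=1\text{ on }(-\infty,0].$$
This is consistent because $\int g=\frac12$. **In the rest of this section, $t_*$ is the largest admissible time such that $A^{-1}\le\varphi\le A$ on $[0,t_*]$.**

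Put $\psi=1/\varphi$ and $\tilde X(t,s)=\psi(t)X(t,s)\varphi(s)$. For $\lambda=2-u\in[-2,2]$ let
$$Z_\lambda=(1-\lambda G)^{-1}G,\qquad z_\lambda=(1-\lambda g)^{-1}g.$$

**Lemma 2.1.** *We have $|\varphi(t)-\varphi(s)|\le o(1)\langle\tau\rangle$. Uniformly in $\lambda$,*
$$|\tilde Z_\lambda(t,s)|\lesssim(1+u\tau)^{-2},\qquad|\tilde Z_\lambda-z_\lambda|_\infty=o(1).$$
*Finally, $z_\lambda(\tau)-\kappa^{-1}e^{-u\tau/\kappa}\to0$ as $u\to0$ and $\tau\to\infty$.*

*Proof.* Let $D_0=(1-2g)(1+I)=1-2g+2\int_\tau^\infty g$. By (2.1), its transform is $(1+p)p\hat c^2/(1+\hat k^2)$. This has no zero and equals $\kappa/2$ at $p=0$. Thus $D_0$ is invertible.

By (2.3) and Condition (2), $\|G-g\|=o(1)$. Hence
$$D_0(1-\mathsf e)\varphi=2(G-g)\varphi=o(1).$$
So $(\mathsf e\varphi)'=\varphi-\mathsf e\varphi=o(1)$, which proves the first claim.

It follows that $|\tilde G-g|_\infty=o(1)$ and, by dominated convergence, $\|\langle\tau\rangle(\tilde G-g)\|=o(1)$. The rows of $2\tilde G$ integrate to exactly one. Therefore
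$$D:=(1-2\tilde G)(1+I)=1-2\tilde G+2\int_{-\infty}^s\tilde G(t,v)\,dv,$$
and $\|D-D_0\|=o(1)$. Thus $B=D^{-1}\tilde G$ converges in both norms to $B_0=D_0^{-1}g$, and $\int B_0=1/\kappa$.

Now $1-\lambda\tilde G=D(1-\mathsf e+uB)$. Put
$$Q_u=(1-\mathsf e+u\mathsf e/\kappa)^{-1}=1+(1-u/\kappa)e^{-u\tau/\kappa},\qquad N=u(B-\mathsf e/\kappa)Q_u.$$
Then
$$\tilde Z_\lambda=Q_u(1+N)^{-1}B.\tag{2.4}$$
Let $N_0$ be $N$ at $\varepsilon=0$. Since $B_0-\mathsf e/\kappa$ is integrable with integral zero, $\|N_0\|\to0$ as $u\to0$. Also $\|N-N_0\|=o(1)$ uniformly in $u$.

So for $u$ below some $u_0>0$, (2.4) yields
$$\|\tilde Z_\lambda\|\lesssim u^{-1},\qquad|\tilde Z_\lambda|_\infty\lesssim1,\qquad|\tilde Z_\lambda-z_\lambda|_\infty=o(1).\tag{2.5}$$
It also yields $|z_\lambda-Q_uB_0|_\infty\to0$ as $u\to0$, which gives the last claim. For $u\ge u_0$, (2.5) follows from (2.1), the Paley–Wiener theorem and compactness.

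Finally, multiplication of a kernel by $\tau$ is a derivation. With $S=(1-\lambda\tilde G)^{-1}=1+\lambda\tilde Z_\lambda$, this gives
$$\tau^2\tilde Z_\lambda=S\big[\tau^2\tilde G+2\lambda(\tau\tilde G)S(\tau\tilde G)\big]S.$$
The kernel in brackets is bounded, by Condition (2) and (2.5). Hence $|\tau^2\tilde Z_\lambda|_\infty\lesssim u^{-2}$. ∎

### 2.3. A spectral representation

Let $U=\sum_{j\ge1}K^j$ and $M=\sup_{[0,t_*]}\varphi\cdot\sup_{[0,t_*]}\psi$.

**Lemma 2.2.** *There is a constant $A_0$, independent of $A$, such that for small $\varepsilon$*
$$|K|\le A_0M\langle\tau\rangle^{-3/2},\qquad|U|\le A_0M\langle\tau\rangle^{-1/2},\qquad|C|\le A_0M^2\langle\tau\rangle^{-1/2}.\tag{2.6}$$
*As $\varepsilon\to0$ and $\tau\to\infty$, respectively $t\to\infty$,*
$$\tilde K\sim\sqrt\kappa\,r(\tau),\qquad\tilde U\sim m_0(\tau)/\sqrt\kappa,\qquad\psi(t)\mu(t)=\varepsilon m_a(t/T)+o(t^{-1/2}).\tag{2.7}$$
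*Suppose that along a sequence $t_*/T\to x_*$ and $\psi(\cdot\,T)$ converges uniformly to a continuous function $\chi$. Then $\varepsilon^{-1}C(xT,yT)\to\mathcal C_\chi(x,y)$ locally uniformly in $0<y<x<x_*$. Here $\mathcal C_\chi$ is given by (1.7) with $\chi^2$ in place of $Y$.*

*Proof.* Let $\rho$ be the semicircle law on $[-2,2]$. Its density is asymptotic to $\sqrt u/\pi$ as $u\to0$. Its orthonormal polynomials $p_j$ satisfy
$$\sum_jp_j(\lambda)x^j=(1-\lambda x+x^2)^{-1},\qquad p_jp_l=\sum_{i=0}^{j\wedge l}p_{j+l-2i}.$$
For $\beta\le1$ put $\rho_\beta(d\lambda)=\rho(d\lambda)/((1-\beta)^2+\beta u)$. Then $\int p_j\,d\rho_\beta=\beta^j$.

By (1.4),
$$Z_\lambda=\sum_jp_j(\lambda)K^{j+1},\qquad\mu=\sum_j\beta_0^jK^j\nu,\qquad C=\sum_jK^j(\Gamma+\mu\otimes\mu)(K^j)^{\mathsf T}.$$
These Volterra series converge absolutely. Comparing coefficients gives
$$K=\int Z_\lambda\,d\rho,\qquad U=\int Z_\lambda\,d\rho_1,\qquad\mu=\nu+\beta_0\int Z_\lambda\nu\,d\rho_{\beta_0},\tag{2.8}$$
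$$C=\Gamma+\mu\otimes\mu+\int Z_\lambda\nu\otimes Z_\lambda\nu\,d\rho_{\beta_0}+\int Z_\lambda\Gamma Z_\lambda^{\mathsf T}\,d\rho.\tag{2.9}$$

Interpolate between the uniform convergence in (2.3) and Lemma 2.1 and the corresponding decay bounds. For small $\varepsilon$ we obtain
$$|\tilde Z_\lambda|\le A_1(1+u\tau)^{-7/4},\qquad|\Gamma|\le A_1\langle\tau\rangle^{-5/4},\qquad|\nu(t)|\le A_1\langle t\rangle^{-5/4}.$$
The constant $A_1$ depends only on the objects at $\varepsilon=0$, and so not on $A$.

With constants of the same kind, $|Z_\lambda\nu(t)|\le\mathrm{const}\cdot M(1+ut)^{-1}$, and $\rho_{\beta_0},\rho_1\le\mathrm{const}\cdot u^{-1/2}du$. The last term of (2.9) is at most a constant times
$$M^2\int_{\mathbb R}\langle\tau-v\rangle^{-5/4}\int_0^4u^{-1/2}(1+u|v|)^{-7/4}\,du\,dv.\tag{2.10}$$
Integration proves (2.6).

We have $\int\nu_0=\lim_{p\downarrow0}\hat c(1-\hat k)=\kappa$, and $\psi\to1$ on bounded intervals. So Lemma 2.1 gives
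$$\psi(t)Z_\lambda\nu(t)=e^{-ut/\kappa}+o(1)\qquad(\varepsilon,u\to0,\ t\to\infty).$$
Dominated convergence in (2.8) now proves (2.7).

For the last claim, substitute $u=\varepsilon^2u'$ in (2.9). The first two terms are $o(\varepsilon)$. The third, divided by $\varepsilon$, tends to $m_a(x+y)/(\chi(x)\chi(y))$.

In the fourth, large $u'$ is negligible by (2.10). By its definition, $\Gamma_0(t+v,t)$ has a limit as $t\to\infty$. Let $\Gamma_*$ be the integral of this limit over $v\in\mathbb R$. Then the fourth term, divided by $\varepsilon$, tends to
$$\frac{\Gamma_*}{\kappa\,\chi(x)\chi(y)}\int_0^yr(x+y-2v)\chi(v)^2\,dv.$$
To find $\Gamma_*$, apply this computation to the constant family $C=c$, $K=k$, $b=0$, for which $\chi=1$. It gives
$$m_0(x-y)=m_0(x+y)+\frac{\Gamma_*}{2\kappa}\big(m_0(x-y)-m_0(x+y)\big).$$
Hence $\Gamma_*=2\kappa$. ∎

### 2.4. Identification of $\varphi$

**Lemma 2.3.** *Every sequence $\varepsilon\to0$ has a subsequence along which $t_*/T\to x_*$ and $\psi(\cdot\,T)$ converges uniformly. The limit $\chi$ is $\frac27$-Hölder on $[0,x_*]$, and $\chi(0)=1$. For $\delta\in(0,1)$,*
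$$\chi=1+m_0*f_\delta+O(\delta^{2/3}),\tag{2.11}$$
*where $f_\delta$ is bounded and, for $x>\delta$,*
$$f_\delta(x)=\chi(x)\big(\mathcal C_\chi(x,x-\delta)-b(x)\big)-\int_0^{x-\delta}r(x-y)\chi(y)\,dy-m_0(x).$$

*Proof.* Let $\alpha(t)=1-\int_0^tK(t,s)ds$. Then $\alpha+U\alpha=1$.

Put $\ell=\delta T$ and $t_-=(t-\ell)_+$. Insert $K=\beta(s)(\partial_sC-V)$ on $[t_-,t]$ and integrate by parts. Since $|\beta'|\lesssim\varepsilon^3$,
$$\alpha(t)=\alpha_\delta(t)+\int_{t_-}^t\beta(s)V(t,s)\,ds+O(\varepsilon^2),$$
where
$$\alpha_\delta(t)=1-\beta(t)+\beta(t_-)C(t,t_-)-\int_0^{t_-}K(t,s)\,ds.$$

The term $O(\varepsilon^2)$ contributes $O(\varepsilon)$ to $U\alpha(t)$. To the term containing $V$ we apply Condition (3), with
$$w(t',s)=U(t,t')\beta(s)\mathbf 1_{\{s<t'<(s+\ell)\wedge t\}}.$$
By (2.6), $\|w(\cdot,s)\|_*^2\lesssim\ell^{3/2}/(\ell+t-s)$ and $\|w(\cdot,s)\|_{L^1}\lesssim\varepsilon^{-1}$. So this term contributes at most a constant times $\delta^{3/4}\log^{1/2}(2/\delta)+\varepsilon^2$.

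By (2.2), $\alpha(t)\to0$ as $\varepsilon\to0$ and $t\to\infty$. In this limit, therefore,
$$\psi(t)=\tilde U(\psi\alpha_\delta)(t)+O(\delta^{2/3})+o(1).$$
Define
$$f_{\delta,\varepsilon}(x)=\begin{cases}m_a(x)-m_0(x)-b(x)\psi(xT),&x\le\delta,\\ \varepsilon^{-1}(\psi\alpha_\delta)(xT)-m_0(x),&x>\delta.\end{cases}$$
Then (2.7) and $m_0*m_0=1$ give
$$\psi(xT)=1+(m_0*f_{\delta,\varepsilon})(x)+O(\delta^{2/3})+o(1).\tag{2.12}$$
This also holds when $xT$ stays bounded, by Lemma 2.1. So it holds uniformly up to $t_*$.

Since $m_0-m_a$ is bounded, $|f_{\delta,\varepsilon}|\lesssim\delta^{-1/2}$. Hence
$$|\psi(xT)-\psi(x'T)|\lesssim\delta^{-1/2}|x-x'|^{1/2}+\delta^{2/3}+o(1).$$
This gives compactness, after extending $\psi$ by a constant beyond $t_*$. The choice $\delta=|x-x'|^{3/7}$ gives the Hölder bound. Lemma 2.2 allows us to pass to the limit in (2.12). ∎

**Lemma 2.4.** $\chi^2=Y$ *on* $[0,x_*]$.

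*Proof.* We may assume $x_*>0$. For a function $f$ extended by zero to negative arguments, define the truncated Marchaud derivative [SKM]
$$\Delta_\delta f(x)=\int_\delta^\infty r(v)\big(f(x)-f(x-v)\big)\,dv.$$
Direct integration shows that $m_0*\Delta_\delta f$ is the convolution of $f$ with $\delta^{-1}j(\cdot/\delta)$, where
$$j(v)=\frac{\sqrt v-\sqrt{(v-1)_+}}{\pi v}.$$
This is a probability density with tail of order $v^{-3/2}$. In particular, $\Delta_\delta f\to(m_0*f)'$ in distributions.

Put $F_\delta=f_\delta-\Delta_\delta(\chi-1)$. By (2.11) and the Hölder bound,
$$|m_0*F_\delta|\lesssim\delta^{2/7}.\tag{2.13}$$
For $x>\delta$ we have $F_\delta(x)=\chi(x)\big(\mathcal C_\chi(x,x-\delta)-m_0(\delta)-b(x)\big)$. With $X=\chi^2$ and $\bar x=x-\delta/2$, this becomes
$$\begin{aligned}\chi(x-\delta)F_\delta(x)={}&m_a(2\bar x)-2^{-1/2}\Delta_{\delta/2}X(\bar x)-b(x)\chi(x)\chi(x-\delta)\\&+m_0(\delta)\big[X(\bar x)-\chi(x)\chi(x-\delta)\big].\end{aligned}\tag{2.14}$$
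In particular, $|F_\delta|\lesssim\delta^{2/7-1/2}$ on compact subsets of $(0,x_*)$.

The last bracket in (2.14) equals $X(\bar x)-\frac12X(x)-\frac12X(x-\delta)+O(\delta^{4/7})$. Since $\frac47>\frac12$, the right side of (2.14) converges in distributions on $(0,x_*)$ to
$$m_a(2\,\cdot)-2^{-1/2}(m_0*X)'-bX.$$

We show that the left side tends to zero. Let $\xi\in C_c^\infty(0,x_*)$, and let $\xi_\delta$ be a mollification of $\xi\,\chi(\cdot-\delta)$ at scale $\delta$. Replacing $\xi\,\chi(\cdot-\delta)$ by $\xi_\delta$ in the integral against $F_\delta$ costs $O(\delta^{4/7-1/2})$.

We can write $\xi_\delta(x)=\int_x^\infty m_0(v-x)\omega_\delta(v)dv$, where
$$\omega_\delta(x)=\int_0^\infty r(v)\big(\xi_\delta(x)-\xi_\delta(x+v)\big)dv=O(\delta^{2/7-1/2}).$$
The function $\omega_\delta$ vanishes beyond $x_*$. By (2.13),
$$\int\xi_\delta F_\delta=\int_0^{x_*}\omega_\delta\,(m_0*F_\delta)=O(\delta^{1/14}).$$

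Thus $(m_0*X)'=\sqrt2\,(m_a(2\,\cdot)-bX)$. Integrate from zero, write $1=m_0*m_0$, and cancel one convolution with $m_0$. The result is (1.5). ∎

### 2.5. Proof of Theorem 1.2

Let $M_1$ be the maximum of $Y^{1/2}$ and $Y^{-1/2}$ on $[0,\Theta]$. Choose $A>2\max(M_1,A_0M_1^4,k(0))$. This is possible because neither $A_0$ nor $Y$ depends on $A$.

By Lemmata 2.3 and 2.4, $\sup_{t\le t_*}|\psi(t)-Y(t/T)^{1/2}|\to0$. Together with (2.6), this shows that all inequalities defining $t_*$ are strict up to time $t_*$ when $\varepsilon$ is small. By continuity, $t_*=\Theta T$. The theorem now follows from Lemma 2.2, since $\Theta$ is arbitrary. ∎

## 3. Application to the SK model

We use the *planted law*
$$\pi_\beta(dJ,\sigma)=2^{-n}\exp\big(\beta H_n(\sigma)-\beta^2(n-1)/4\big)\,\mathbb P(dJ).$$
Under $\pi_\beta$, the variables $\sigma_i\sigma_jJ_{ij}$, $i<j$, are independent $N(\beta/n,1/n)$. In this section $\bar E$ denotes expectation for the dynamics started from $\pi_{\beta_0}$.

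The Appendix shows that $\bar EC_n\to C$ and $\bar ER_n\to R$. It also shows that $\sigma_1(0)\,(\sigma_1(\cdot),h_1(\cdot))$ converges to the single-spin process in finite-dimensional distributions.

### 3.1. Entropy production

By exchangeability, $\bar Eh_1(t)^2\le4\bar E\|J\|_{\rm op}^2$ is bounded. Gaussian integration by parts in (1.1) therefore gives
$$\mathcal E(t):=\lim_n\frac1n\bar EH_n(\sigma(t))=\frac{\beta_0}2\mu(t)^2+\int_0^tK(t,s)C(t,s)\,ds.\tag{3.1}$$
Define
$$\Sigma(t)=\int_0^t\beta'(v)\Big(\frac{\beta(v)}2-\mathcal E(v)\Big)dv.$$
Let $S_n(t)$ be the relative entropy of the law of $(J,\sigma(t))$ with respect to $\pi_{\beta(t)}$.

**Lemma 3.1.** *We have $\limsup_nS_n(t)/n\le\Sigma(t)\le(\int_0^t|\beta'|)^2$. For any $t_*$ and bounded $w$ supported in $\{0<s<t<t_*\}$,*
$$\Big|\iint wV\Big|\le3\,\Sigma(t_*)^{1/2}\Big(\int\big\langle w(\cdot,s),Cw(\cdot,s)\big\rangle_{L^2}\,ds\Big)^{1/2}+\Sigma(t_*)\sup_s\|w(\cdot,s)\|_{L^1}.\tag{3.2}$$

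*Proof.* Let $\tanh h_i'$ be the conditional mean of $\sigma_i(s)$, given $J$ and the other spins at time $s$. Put
$$d_i=(\tanh h_i'-\tanh h_i)(h_i'-h_i)\ge0,\qquad\mathcal D_n(s)=\frac1n\sum_i\bar Ed_i.$$
Differentiating the entropy gives
$$\frac{S_n(t)}n+\int_0^t\mathcal D_n=\frac1n\int_0^t\beta'\Big(\frac{\beta(n-1)}2-\bar EH_n\Big).$$
The right side tends to $\Sigma(t)$, so each term on the left has upper limit at most $\Sigma(t)$.

Under $\pi_\beta$, $H_n$ is Gaussian with mean $\beta(n-1)/2$ and variance $(n-1)/2$. The entropy inequality gives $|\mathcal E-\beta/2|\le\sqrt\Sigma$. This proves $\Sigma(t)\le(\int_0^t|\beta'|)^2$.

Next let $u_i=P_{s,t}\sigma_i$, and write $u_i=u_i^0+\sigma_i\partial_iu_i$. The backward equation gives
$$\partial_s\bar E[\sigma_i(s)\sigma_i(t)]=\bar E[L_s(\sigma_iu_i)-\sigma_iL_su_i]=\bar E\big[(\tanh h_i-\sigma_i)(u_i^0-\sigma_i\partial_iu_i)\big].$$
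Subtracting the response, we obtain
$$V_n:=\partial_s\bar EC_n-\bar ER_n=\frac1n\sum_i\bar E\big[(\tanh h_i-\tanh h_i')\,\bar u_i\big].$$
Here $\bar u_i=u_i^0+\tanh h_i\,\partial_iu_i$ is the heat-bath average of $u_i$ over spin $i$.

Put $X_i=\int w(t,s)u_i\,dt$, with heat-bath average $\bar X_i$. Then $|X_i|\le\|w(\cdot,s)\|_{L^1}$. By Jensen's inequality,
$$\frac1n\sum_i\bar EX_i^2\le q_n(s):=\big\langle w(\cdot,s),(\bar EC_n)w(\cdot,s)\big\rangle_{L^2}.$$

Where $|h_i-h_i'|\le1$, the two conditional laws of spin $i$ have ratio at most $e^2$. There $\bar X_i^2$ is at most $e^2$ times the conditional mean of $X_i^2$, and we use $|\tanh h_i-\tanh h_i'|\le\sqrt{d_i}$. Elsewhere we use $|\tanh h_i-\tanh h_i'|\le d_i$. Hence
$$\Big|\int w(t,s)V_n(t,s)\,dt\Big|\le e\sqrt{\mathcal D_n(s)q_n(s)}+\mathcal D_n(s)\|w(\cdot,s)\|_{L^1}.$$
Integrate in $s$ and apply Cauchy–Schwarz. The $V_n$ are uniformly bounded and converge weakly to $V$, so (3.2) follows. ∎

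### 3.2. Proof of Proposition 1.3

For $\beta\equiv1$ the dynamics is stationary and reversible, and $V=0$. So $c(t)=\int e^{-\lambda t}\varrho(d\lambda)$ for a probability measure $\varrho$, and $R=-c'\le1$. Put $q=\varrho(\{0\})$. We have $q<1$, since $-c'(0)=E\operatorname{sech}^2h(0)>0$.

*Step 1: a reversible embedding.* We use the Ornstein–Uhlenbeck embedding that also appears in [Sz]. First replace $\varrho$ in (1.1) by a finitely supported probability measure $\sum_l\varrho_l\delta_{\lambda_l}$ with $\lambda_0=0$ and $\varrho_0=q$. Then $h=\sum_lX_l$, where
$$dX_l=-\lambda_l(X_l-\varrho_l\sigma)\,dt+\sqrt{2\lambda_l\varrho_l}\,dB_l.$$
After a random global sign change, $(\sigma,X)$ is stationary. In its stationary law $\sigma$ is uniform and, given $\sigma$, the $X_l$ are independent $N(\varrho_l\sigma,\varrho_l)$.

The spin part and the diffusion part of the generator $\mathcal L$ are each symmetric for this law. So $\|f\|_p^2=E[f(p-\mathcal L)^{-1}f]$ increases when either part is dropped. We use two consequences.

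(a) If $f=(\sigma-\tanh h)f_1(X)$, then $\|f\|_p^2\le Ef^2$. Indeed, the spin part maps $f$ to $-f$.

(b) Suppose $f=f(\sigma,h)$ is orthogonal, given $\sigma$, to $1,h,h^2$. Then $\|f\|_p^2\le\widehat{c^3}(p)\,Ef^2$, by Mehler's formula.

The inequalities obtained below pass to the limit as the finitely supported measures tend to $\varrho$. This is because the single-spin processes converge, by the density formula (4.2).

*Step 2: $q=0$.* Suppose $q>0$. Then $E[\sigma|X_0]=\tanh X_0$, so
$$E[\sigma-\tanh h\mid\sigma,X_0]=\alpha(X_0)(\sigma-\tanh X_0),\qquad\alpha(X_0)=\frac{E[\operatorname{sech}^2h\mid X_0]}{\operatorname{sech}^2X_0}\ge Ee^{-2|h-X_0|}.$$
Thus $f=\sigma-\tanh X_0-(\sigma-\tanh h)/\alpha(X_0)$ is bounded, and centred given $(\sigma,X_0)$. Mehler's formula gives $\|f\|_p^2\lesssim\hat c(p)-q/p$.

Combine this with (a), pass to the limit, and let $p\downarrow0$. We get
$$q=\lim_{p\downarrow0}p\hat c(p)\le E\tanh^2X_0<E[X_0\tanh X_0]=E[\sigma X_0]=q,$$
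which is a contradiction.

*Step 3: the rate.* Given $\sigma=1$, the density of $h$ multiplied by $1-\tanh h$ is even. Also $E[(2-h)h\mid\sigma=1]=0$. By solving a $2\times2$ Gram system, we can therefore choose constants $\alpha_1,\alpha_2$ such that
$$2\sigma-h-(\sigma-\tanh h)(\alpha_1+\alpha_2h^2)$$
satisfies the hypothesis of (b). Hence $\|2\sigma-h\|_p^2\lesssim1+\widehat{c^3}(p)$.

In the limiting process, (1.1) and reversibility determine the correlations of $h$. With $y=p\hat c$, the transform of $E\sigma(0)h(t)$ is $(2-y)\hat c$. That of $Eh(0)h(t)$ is $2\hat c+(1-y)(2-y)\hat c$. Therefore
$$p\hat c^2(1+p\hat c)=\|2\sigma-h\|_p^2\lesssim1+\widehat{c^3}(p).\tag{3.3}$$

Take $p=1/t$. Since $c$ decreases, $tc(t)^2\lesssim\Psi(t):=1+\int_0^tc^3$. Thus $\Psi'\lesssim c(t)\Psi/t$. As $c(t)\to0$, this gives $\Psi(t)=t^{o(1)}$. Then $c(t)\le t^{-1/2+o(1)}$, so $\Psi$ is bounded.

The middle term of (3.3) is positive and increases as $p\downarrow0$. Hence $p\hat c^2\to\kappa\in(0,\infty)$. Karamata's Tauberian theorem for monotone functions gives (1.2). ∎

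### 3.3. Conditions (1) and (3)

From now on the protocol is (1.3). By Lemma 3.1, $\Sigma\lesssim\varepsilon^2$ on $[0,\Theta T]$.

*Condition (1).* Talagrand's inequality [Ta] bounds the squared quadratic transport distance to a standard Gaussian measure by twice the relative entropy. It couples the matrix $(\sigma_i(s)\sigma_j(s)J_{ij})$ to its counterpart under $\pi_1$, at mean distance $O(\varepsilon)$ in operator norm as $n\to\infty$. Lemma 4.2(a) then gives $C(t,s)=c(\tau)+O(\varepsilon)$ for $\tau\le\tau_0$.

By (3.2), the integral of $V$ over any rectangle of bounded size tends to zero uniformly. The functions $R$ are equicontinuous on $\{\tau\le\tau_0\}$, by Lemma 4.2(b). So $R-k\to0$ uniformly there, and the same holds for $K-k$.

*Condition (3).* Insert $K=\beta(s)(\partial_sC-V)$ in (3.1) and integrate by parts:
$$\frac{\beta(t)}2-\mathcal E(t)=\frac12\int_0^t\beta'(s)C(t,s)^2\,ds+\int_0^t\beta(s)C(t,s)V(t,s)\,ds.$$
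Let $t_*$ be admissible. The first term contributes $O(\varepsilon^4\log(1/\varepsilon))$ to $\Sigma(t_*)$.

For the second, use (3.2) with $w=\beta'(t)\beta(s)C(t,s)$. Here $\|w(\cdot,s)\|_*^2\lesssim\varepsilon^6T^{1/2}$ and $\|w(\cdot,s)\|_{L^1}\lesssim\varepsilon^2$. Thus
$$\Sigma(t_*)\lesssim\varepsilon^4\log(1/\varepsilon)+\varepsilon^{3/2}\Sigma(t_*)^{1/2}+\varepsilon^2\Sigma(t_*).$$
It follows that $\Sigma(t_*)\lesssim\varepsilon^3$. Substituting this in (3.2) gives Condition (3). ∎

### 3.4. A path representation

Fix an admissible $t_*$. Put $\bar k(\tau)=\sup_t|K(t,t-\tau)|$ and $\bar\beta=\max(1,\sup\beta)$. By (2.2), which uses only Condition (1), $\bar\beta\int\bar k\le1+o(1)$.

We generalize the single-spin process in three ways.

- The process $\eta$ is replaced by a given bounded function $y$.
- The initial spin has mean $\zeta\in[-1,1]$, and $\beta_0\mu$ in (1.1) is replaced by $\zeta\beta_0\mu$.
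- There is a finite family $\mathcal H$ of disjoint intervals $[v,u)$, called *holes*. In a hole the spin is zero. At its right end the spin is redrawn uniformly from $\{-1,1\}$.

Write $\mathbf E^{\mathcal H}$ for the expectation at fixed $y,\zeta$, and $\nabla$ for the derivative in $y$. Smoothness in $y$ follows from (4.2). Write $E^{\mathcal H}$ for the expectation with $\zeta=1$ and $y=\eta$, averaged over $\eta$. We consider products
$$F=\prod_{j=1}^mf_j(h(t_j)),\tag{3.4}$$
where each $f_j$ is $\tanh$ or one of its derivatives.

Together with the accumulated field $y_v=y+\zeta\beta_0\mu+\int_0^vK(\cdot,s)\sigma(s)ds$, the spin is a Markov process. Write the conditional expectation of $F$ given the state $(\sigma,y_v)$ at time $v$ as $\Phi(v,y_v)+\sigma\,\mathsf d(v,y_v)$. Outside the holes, the backward equation is
$$\partial_v(\Phi+\sigma\mathsf d)+\sigma\nabla(\Phi+\sigma\mathsf d)[K(\cdot,v)]+(\tanh h(v)-\sigma)\mathsf d=0.$$
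The part of this equation that is odd in $\sigma$ does not contain $\tanh$. Also $\mathsf d$ vanishes at $v^+$, which denotes the start of the next hole, or $t_*$ if there is none. Therefore
$$\mathsf d(v,y_v)=\int_v^{v^+}e^{-(u-v)}\,\nabla\Phi(u,y_v)[K(\cdot,u)]\,du.\tag{3.5}$$

Now $\Phi(u,y_v)$ is exactly the conditional expectation of $F$ when the hole $[v,u)$ is added. So Duhamel's formula gives a closed recursion for the measure $\nabla\mathbf E^{\mathcal H}F$:
$$\begin{aligned}\nabla\mathbf E^{\mathcal H}F(dv)={}&\sum_j\beta(t_j)\,\mathbf E^{\mathcal H}\Big[\frac{\partial F}{\partial h(t_j)}\Big]\delta_{t_j}(dv)\\&+\mathbf 1_{\{v\notin\cup\mathcal H\}}\,\beta(v)\,dv\int_v^{v^+}e^{-(u-v)}\,\nabla\mathbf E^{\mathcal H\cup\{[v,u)\}}\big[F\operatorname{sech}^2h(v)\big][K(\cdot,u)]\,du.\end{aligned}\tag{3.6}$$
Its iteration converges because the times are ordered. We also have
$$\mathbf E^\emptyset\sigma(t)=\zeta e^{-t}+\int_0^te^{-(t-v)}\,\mathbf E^\emptyset\tanh h(v)\,dv.\tag{3.7}$$

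A *path* $\gamma$ from $s$ to $t$ is a family of holes $[v_i,u_i)$ with $s=v_1<u_1<v_2<\dots<v_m<u_m=t$. From (3.6) and (3.7),
$$K(t,s)=\sum_{m\ge1}\int W(\gamma)\prod_{i\le m}e^{-(u_i-v_i)}\prod_{i<m}K(v_{i+1},u_i)\,du_i\,dv_{i+1},\tag{3.8}$$
where
$$W(\gamma)=E^\gamma\prod_{i\le m}\beta(v_i)\operatorname{sech}^2h(v_i).$$
The kernel $\bar k$ has mass close to one, so summing (3.8) uniformly in $t_*$ requires a gain from $W$.

**Lemma 3.2.** *Put $\omega(v)=\operatorname{sech}^2\big(\frac12(|\eta(v)|-3)_+\big)$. For $y=\eta$ and any spin history with values in $[-1,1]$, we have $\operatorname{sech}^2h(v)\le\omega(v)$. There is an absolute constant $\vartheta<1$ such that $E\prod_{i\le l}\omega(v_i)\le\vartheta^{6l}$ whenever the $v_i$ are at mutual distance at least one.*

*Proof.* The first claim holds because $|\mu|+\|K\|\le3$.

The processes $\eta$ and $\sigma$ have the same second moments. So the conditional variance of $\eta(t)$ given $\eta|_{[0,t-1]}$ is the squared $L^2$ distance from $\sigma(t)$ to the linear span of $\sigma(s)$, $s\le t-1$.

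Given $\eta$ and the spin up to time $t-1$, each value of $\sigma(t)$ has probability at least
$$\frac12\int_{t-1}^te^{v-t}\big(1-\tanh(2|\eta(v)|+6)\big)\,dv.$$
The mean of this quantity is a positive absolute constant. Hence the conditional variance of $\eta(t)$ is bounded below, and the conditional mean of $\omega(t)$ is bounded away from one. Now condition successively. ∎

Call a step from $v_i$ to $v_{i+1}$ *long* if its length is at least one. Put
$$\mathsf p(\tau)=\bar\beta\,(\bar k*\mathsf e)(\tau)\,\vartheta^{\mathbf 1_{\{\tau\ge1\}}},\qquad\varpi(d\tau)=\delta_0(d\tau)+\mathbf 1_{\{\tau>0\}}\langle\tau\rangle^{-3/2}d\tau.$$
Then $\mathsf p\lesssim\langle\tau\rangle^{-3/2}$ and $\int\mathsf p\le1-(1-\vartheta)/e+o(1)$, which is less than one.

Among $l$ steps of total length $\tau$, one has length at least $\tau/l$. So any kernel with $|X|\lesssim\langle\tau\rangle^{-3/2}$ satisfies
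$$|X^l|\lesssim l^{5/2}\|X\|^{l-1}\langle\tau\rangle^{-3/2}.\tag{3.9}$$
In particular, $\sum_{l\ge0}(1+l)^d\,\mathsf p^{*l}\lesssim\varpi$ for every fixed $d$.

**Lemma 3.3.** *Let $F$ be as in (3.4), with $f_j\in\{\tanh,\operatorname{sech}^2\}$, and let $1\le d\le3$. At $y=\eta$,*
$$|\nabla^d\mathbf E^{\mathcal H}F|(d\mathbf s)\le\Xi(\mathbf s,\eta)\,\mathcal N(d\mathbf s),\qquad E\,\Xi(\mathbf s,\eta)^2\le1.$$
*Here $\mathcal N$ is deterministic, and each of its one-dimensional marginals is $\lesssim m^3\sum_j\varpi(t_j-ds)$. Neither $\Xi$ nor $\mathcal N$ depends on $\mathcal H$ or $\zeta$. The same bound holds for derivatives at later times when the process is restarted from any history with values in $[-1,1]$.*

*Proof.* Iterate (3.6). One differentiation creates a chain of new times $v$, each carrying a factor $\operatorname{sech}^2h(v)$. The chain starts at the argument of the derivative. It ends by differentiating a factor that was already present, and it may have no steps. A step has weight at most $\bar\beta\,\bar k*\mathsf e$.

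After $d$ differentiations we have a forest of $d$ chains, rooted at the $t_j$. At most three derivatives fall on the factors, and the derivatives of $\operatorname{sech}^2$ are bounded by multiples of $\operatorname{sech}^2$. So the remaining expectation is at most a constant times $\prod\omega(v)$, taken over all new times. This bound does not depend on $\mathcal H$, $\zeta$ or the history.

Apply Lemma 3.2 to the lower ends of the long steps, in the chain that has most of them. It shows that the $L^2$ norm of $\prod\omega(v)$ is at most $\vartheta$ to the power of the total number of long steps.

Let $\mathcal N$ be a constant times the sum over forests, with weight $\mathsf p$ per step. Minkowski's inequality gives the bound on $\Xi$.

If the chains have $l$ steps in total, there are at most $(m+l)^3$ ways to attach them. To compute a marginal, integrate out all steps that are not on the route from the chosen argument to its root. Each such step gives a factor $\int\mathsf p<1$. Apply (3.9) to the route, and sum over the lengths. ∎

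We record four consequences. Below, $m^{O(1)}$ denotes a fixed power of $m$.

**(i)** By (3.5), the supremum of $|\mathsf d(v,\cdot)|$ over histories has $L^2$ norm $\lesssim m^3\sum_{j:t_j>v}\langle t_j-v\rangle^{-3/2}$.

**(ii)** We have $\partial_\zeta\mathbf E^{\mathcal H}F=\nabla\mathbf E^{\mathcal H}F[\beta_0\mu]+\mathsf d(0,y_0)$, where the last term is absent if a hole starts at zero. So, by (3.5), each $\zeta$-derivative is bounded like a $y$-derivative integrated against $\langle s\rangle^{-1/2}$.

**(iii)** By (3.7), Lemma 3.3, (i) and (ii) also hold for $F=\sigma(t)$ and $\mathcal H=\emptyset$, with $m=1$ and $t_1=t$.

**(iv)** Convolution with $\varpi$, or with its reflection, preserves the bound $\langle\cdot\rangle^{-d/2}$ for $d\le3$, up to a constant. Also $\prod_{l\le d}\langle x_l\rangle^{-1/2}\le\sum_{l\le d}\langle x_l\rangle^{-d/2}$. Thus integrals of such products against the measures $\mathcal N$ are controlled by their one-dimensional marginals.

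### 3.5. Condition (2)

Consider two observables $F,F'$, and write $\bar F,\bar F'$ for their conditional means given $\eta$. At fixed $\eta$, their Doob martingales jump by $\pm2\mathsf d$ and $\pm2\mathsf d'$ at spin flips. They jump by $\pm\mathsf d$ and $\pm\mathsf d'$ at the right ends $u_i$ of the holes. Therefore
$$|\operatorname{Cov}(F,F'\mid\eta)|\le4\int\sup|\mathsf d(v)\mathsf d'(v)|\,dv+\sum_i\sup|\mathsf d(u_i)\mathsf d'(u_i)|.\tag{3.10}$$
Let $\eta_\theta$ be a copy of $\eta$ having correlation $\theta$ with it. Gaussian interpolation and Taylor's formula give
$$\begin{aligned}\operatorname{Cov}(\bar F,\bar F')={}&\sum_{1\le j<d}\frac1{j!}\big\langle E\nabla^j\bar F,\,C^{\otimes j}E\nabla^j\bar F'\big\rangle\\&+\int_0^1\frac{(1-\theta)^{d-1}}{(d-1)!}\,E\big\langle\nabla^d\bar F(\eta),\,C^{\otimes d}\nabla^d\bar F'(\eta_\theta)\big\rangle\,d\theta.\end{aligned}\tag{3.11}$$

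**The bound on $\nu$.** Let $f(\zeta)$ be the mean of $\sigma(t)$, averaged over $\eta$. It is odd, and $f(1)=\mu(t)$. By (i)–(iv),
$$f'(1)=\beta_0K\mu(t)+O(\langle t\rangle^{-3/2}),\qquad\sup|f'''|\lesssim\langle t\rangle^{-3/2}.$$
Since $f(0)=f''(0)=0$, we have $|f(1)-f'(1)|\le\sup|f'''|$. Hence $|\nu(t)|\lesssim\langle t\rangle^{-3/2}$.

**The bound on $\Gamma$.** Take $F=\sigma(t)$ and $F'=\sigma(s)$, with $s\le t$. By (i), the mean of (3.10) is $\lesssim\langle\tau\rangle^{-3/2}$.

Use (3.11) with $d=3$. The term $j=1$ is $KCK^{\mathsf T}(t,s)$. The remainder is $\lesssim\langle\tau\rangle^{-3/2}$, by (iv).

In the term $j=2$, $E\nabla^2\bar F$ vanishes at $\zeta=0$, by spin-flip symmetry. Write it as the integral of its $\zeta$-derivative. By (ii) and (iv), this term is $\lesssim\langle\tau\rangle^{-3/2}+\langle t\rangle^{-3/2}$. Hence $|\Gamma|\lesssim\langle\tau\rangle^{-3/2}$.

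**The bound on $G$.** We first show that $W$ nearly factorizes across a long gap.

**Lemma 3.4.** *Let the path $\gamma'$ begin at a time $\ell$ after $\gamma$ ends. Let $m$ be their total number of holes, and $|\gamma|$ the total length of the holes of $\gamma$. Then*
$$|W(\gamma\cup\gamma')-W(\gamma)W(\gamma')|\lesssim\bar\beta^{\,m}m^{O(1)}(1+|\gamma|)\langle\ell\rangle^{-1}.$$

*Proof.* Let $F$ and $F'$ be the products of the factors $\operatorname{sech}^2h(v_i)$ for the two paths. Later holes do not affect $F$, so $E^{\gamma\cup\gamma'}F=E^\gamma F$.

Removing a hole $[v_i,u_i)$ of $\gamma$ changes the state at time $u_i$ in two ways. It changes the spin, and it changes the accumulated field by at most $\int_{v_i}^{u_i}|K(\cdot,s)|ds$. Remove the holes one by one, using (i) and Lemma 3.3. This gives
$$|E^{\gamma\cup\gamma'}F'-E^{\gamma'}F'|\lesssim m^{O(1)}(1+|\gamma|)\langle\ell\rangle^{-3/2}.$$

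It remains to bound the covariance of $F$ and $F'$ under $E^{\gamma\cup\gamma'}$. The mean of (3.10) is $\lesssim m^{O(1)}\langle\ell\rangle^{-3/2}$. In (3.11) with $d=2$, the remainder is $\lesssim m^{O(1)}\langle\ell\rangle^{-1}$, by (iv).

Since $F'$ is even, $E\nabla\bar F'$ vanishes at $\zeta=0$. All times in $F'$ are at least $\ell$. So (ii) and (iv) bound the term $j=1$ by $m^{O(1)}\langle\ell\rangle^{-1}$ as well. ∎

Split $K=K_{\le L}+K_{>L}$ according to whether $\tau\le L$. Let $G_L$ be the part of (3.8) in which all gaps $v_{i+1}-u_i$ are at most $L$. Cut every other path at its last gap longer than $L$. This gives
$$K=G_L+G_LK_{>L}K+\Omega_L,\tag{3.12}$$
where $\Omega_L$ is the sum over cut paths with weight $W(\gamma\cup\gamma')-W(\gamma)W(\gamma')$.

By Lemma 3.2, this weight is at most $\bar\beta^m\vartheta^{6l}$ in absolute value, where $l$ counts the long steps within $\gamma$ and $\gamma'$. Take this bound to the power $\frac14$ and that of Lemma 3.4 to the power $\frac34$. The weight is then
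$$\lesssim\bar\beta^m\vartheta^l\,m^{O(1)}(1+|\gamma|)\,L^{-3/4}.$$
The factor $|\gamma|$ only replaces one kernel $\mathsf e$ by $\tau\mathsf e$, in at most $m$ ways. Summing as in (3.9), we obtain
$$|\Omega_L|\lesssim L^{-3/4}\langle\tau\rangle^{-3/2},\qquad|G_L|\lesssim\langle\tau\rangle^{-3/2}.\tag{3.13}$$

Equation (3.12) says that $(1+G_LK_{\le L})K=G_L(1+K^2)+\Omega_L$. Hence
$$G=(1+G_LK_{\le L})^{-1}G_L+(1+G_LK_{\le L})^{-1}\Omega_L(1+K^2)^{-1}.\tag{3.14}$$

For the first term, note that multiplication by $e^{\tau/L}$ respects products of kernels. Moreover,
$$\int_0^L(e^{\tau/L}-1)\bar k+\int_L^\infty\bar k\lesssim L^{-1/2}.$$
The series (3.8) is dominated by a geometric series in $\mathsf p$. So, as $L\to\infty$, each of $K_{\le L}$, $G_L$, $e^{\tau/L}K_{\le L}$ and $e^{\tau/L}G_L$ tends to $K$ in $\|\cdot\|$, uniformly in small $\varepsilon$. Also $e^{\tau/L}G_L$ stays bounded pointwise. Since $1+k*k$ is invertible, the first term of (3.14) is $\lesssim e^{-\tau/L}$ for large $L$ and small $\varepsilon$.

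For the second term, let $X$ be $K^2$ or $G_LK_{\le L}$. Choose a bounded, compactly supported $f$ with $\|(1+f)(1+k*k)-1\|\le\frac14$. Then $N=1-(1+f)(1+X)$ satisfies $\|N\|\le\frac12$ and $|N|\lesssim\langle\tau\rangle^{-3/2}$. By (3.9),
$$(1+X)^{-1}=\sum_lN^l(1+f)=1+O(\langle\tau\rangle^{-3/2}).$$

Together with (3.13), this gives
$$|G(t,s)|\lesssim e^{-\tau/L}+L^{-3/4}\langle\tau\rangle^{-3/2}$$
for all $L$ above a constant $L_0$. Taking $L=\max(L_0,\tau^{8/9})$ yields $|G|\lesssim\langle\tau\rangle^{-13/6}$.

All these estimates are uniform in $t_*$ and hold for $\varepsilon=0$. Condition (2) is proved. ∎

### 3.6. Proof of Theorem 1.4

Proposition 1.1 gives the almost sure limit in $n$. By Proposition 1.3 and Sections 3.3 and 3.5, the limiting functions satisfy the hypotheses of Theorem 1.2. Since $K/R=\beta(s)\to1$, the claim follows. ∎

### 3.7. Proof of Theorem 1.5

Use (1.6) with $M=1$. It expresses $Y$ as the convolution of two nonnegative integrable functions. The first has integral one and is asymptotic to $2r(2x)$. The second is asymptotic to $a^{-2}r(2x)$, because $1-b$ has compact support. Hence
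$$Y(x)\sim\Lambda\,r(2x),\qquad\Lambda=a^{-2}+2\int_0^\infty Y.$$

Split the integral in (1.7) at $v=y/2$, and let $y\to\infty$. The first part, together with $m_a(x+y)$, is $(\Lambda+o(1))\,r(x+y)$. The second part is $O(Y(y)m_0(x-y))$. If $x-y=z$ is fixed, it is asymptotic to $Y(y)m_0(z)$. Since
$$\frac{r(x+y)}{\sqrt{r(2x)r(2y)}}=\Big(\frac{2\sqrt{xy}}{x+y}\Big)^{3/2},$$
this proves (1.8) and the first limit in (1.9).

For fixed $y$, (1.7) gives $\mathcal C(x,y)=O(x^{-3/4})$. The limit of the response follows from $Y(y)/Y(\theta y)\to\theta^{3/2}$.

In the critical case, $m_a(2\,\cdot)-bY$ is positive and integrable, with tail $O(x^{-3/2})$. So (1.5) gives $Y(x)\sim\Lambda'x^{-1/2}$ for some $\Lambda'>0$. Therefore
$$\sqrt y\;\mathcal C(\theta y,y)\to2\theta^{1/4}\int_0^1r(1+\theta-2v)\,\frac{dv}{\sqrt v}=\frac{2\theta^{1/4}}{(1+\theta)\sqrt{\pi(\theta-1)}}.\qquad∎$$

## 4. Appendix

We prove Proposition 1.1 and the finite-volume estimates used in Section 3. We may assume $\|J\|_{\rm op}\le5$. Under $\mathbb P$, and under $\pi_\beta$ for $\beta\le2$, this fails with exponentially small probability.

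Write $|\partial F|^2=\sum_j(\partial_jF)^2$, and let $\sigma^j$ be $\sigma$ with spin $j$ flipped. The first lemma is a Bakry–Émery computation.

**Lemma 4.1.** *There is an absolute constant $c_1$ with $\sup|\partial P_{s,t}F|\le e^{c_1(t-s)}\sup|\partial F|$.*

*Proof.* Put $D_{ij}=\partial_j\tanh h_i=\beta J_{ij}\operatorname{sech}^2h_i\,(1+O(|J_{ij}|))$. The matrix $D$ has bounded operator norm, and $D_{ij}^2\lesssim J_{ij}^2(1-\sigma_i\tanh h_i)$. The product rule gives
$$\partial_jLF=L\partial_jF-\partial_jF+\sum_iD_{ij}\,(\partial_iF-2\sigma_j\partial_i\partial_jF).\tag{4.1}$$
Also $L(f^2)-2fLf=2\sum_i(1-\sigma_i\tanh h_i)(\partial_if)^2$.

Apply the last identity to $f=\partial_jF$ and sum over $j$. By Cauchy–Schwarz and $\sum_iJ_{ij}^2\le25$, the resulting positive term absorbs the second derivatives in (4.1). Thus
$$L|\partial F|^2-2\,\partial F\cdot\partial LF\ge-2c_1|\partial F|^2.$$
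Now differentiate $P_{s,v}|\partial P_{v,t}F|^2$ in $v$. ∎

An *observable* is a random variable of the form
$$O=\frac1n\sum_if\big(\sigma_i(t_0),(J\sigma(t_0))_i\big)\,\sigma_i(t_1)\cdots\sigma_i(t_l),\qquad t_0\le\dots\le t_l,$$
where $f$ is bounded and has two bounded derivatives in its second argument.

**Lemma 4.2.** *(a) From any fixed initial configuration, $\operatorname{Var}O\lesssim1/n$. The mean of $O$ is Lipschitz in $J$ for the operator norm, and in $\beta(\cdot)$ for the supremum norm. Decoupling one spin changes it by $O(n^{-1/2})$. The constants depend only on $f$, $l$ and $t_l$.*

*(b) $C_n$ is Lipschitz, and $R_n$ is $\frac12$-Hölder on $\{\tau\le\tau_0\}$. The constants depend only on $\tau_0$ and on a bound for $|\beta'|$.*

*Proof.* (a) Consider the conditional mean of $O$ at any time, as a function of the current configuration. We claim that its gradient has norm $\lesssim n^{-1/2}$.

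First take $\sum_iw_i\sigma_i(t_1)\cdots\sigma_i(t_l)$, with fixed $w$. Flipping coordinate $j$ of a recorded configuration changes it by at most $2|w_j|$. By Lemma 4.1 and backward induction, its conditional mean $\Phi_w$ has gradient $\lesssim|w|$.

At time $t_0$ the weights $w_i=f/n$ depend on $\sigma$. This adds to the gradient the term
$$\Phi_{\partial_jw}(\sigma^j)=\Phi_{\partial_jw}(\sigma)+O(|\partial_jw|).$$
The matrix $(n\,\partial_jw_i)$ has bounded operator norm, and $\Phi_w$ is linear in $w$ with coefficients bounded by one. So this term has norm $\lesssim n^{-1/2}$. Lemma 4.1 extends the claim to times before $t_0$.

The variance bound follows by computing the bracket of the Doob martingale. The remaining statements follow from Duhamel's formula and Cauchy–Schwarz.

(b) The derivatives of $C_n$, and $\partial_tR_n$, are bounded by $2$. By (4.1) and Lemma 4.1, the process $s\mapsto(\partial_iP_{s,t}\sigma_i)(\sigma(s))$ has bounded drift and bounded bracket rate. Finally, $\frac1n\sum_iE_J|h_i(s)-h_i(s')|^2\lesssim|s-s'|$. ∎

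**Proof of Proposition 1.1.** Start first from $\pi_{\beta_0}$. By a gauge transformation we may take $\sigma(0)=(1,\dots,1)$ and $J_{ij}\sim N(\beta_0/n,1/n)$. Pass to a subsequence along which $\bar EC_n$ and $\bar ER_n$ converge locally uniformly, to $C$ and $R$.

*Step 1: concentration.* By Lemma 4.2(a) and Gaussian concentration, $E_JO$ deviates from its mean by a fixed amount only with exponentially small probability. Moreover, $O-E_JO\to0$ in probability.

The score for a perturbation of $h_i$ is the martingale
$$M_i(s)=\frac12\int_0^s(1+\sigma_i\tanh h_i)(v-)\,d\sigma_i(v)+\frac12\int_0^s\sigma_i\operatorname{sech}^2h_i\,dv.$$
Thus $\int_0^sR_n(t,v)dv=E_J\,\sigma(t)\cdot M(s)/n$. Riemann sums approximate $\sigma(t)\cdot M(s)/n$ in $L^1$, uniformly in $n$, by finite sums of observables. Hence, in probability,
$$\frac{\sigma(t)\cdot\sigma(s)}n\to C(t,s),\qquad\frac{\sigma(t)\cdot M(s)}n\to\int_0^{s\wedge t}R(t,v)\,dv.$$
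The same limits hold for the *cavity system*, in which spin $1$ is decoupled.

*Step 2: the cavity field.* Relative to a spin $x(\cdot)$ that flips at rate $\frac12$, a heat-bath spin in the field $h$ has density
$$\Lambda(x,h)=\exp\Big(\frac12\int x\tanh h\Big)\prod_{\text{jumps }v}\big(1-x(v-)\tanh h(v)\big).\tag{4.2}$$
So we may fix the path $x$ of spin $1$, let each other spin feel the extra field $\beta(t)J_{1j}x(t)$, and weight the result by $\Lambda(x,h_1)$.

Write $J_{1j}=\beta_0/n+g_j$ and $X_j=\int\beta x\,dM_j$. The vector $g$ is independent of the cavity system. The log-likelihood of the other spins, relative to the cavity system, is
$$\sum_j\Big(J_{1j}X_j-\tfrac12J_{1j}^2X_j'+O\big(|J_{1j}|^3(1+N_j)\big)\Big).$$
Here $N_j$ counts the jumps of spin $j$, and $|X_j'|\lesssim1+N_j$.

Both $(X_j)_j$ and $(X_j^2-X_j')_j$ are terminal values of orthogonal martingales with bounded second moments. So the log-likelihood equals $g\cdot X-|X|^2/(2n)+o(1)$ in probability. The exponential of the main term has mean one and is uniformly integrable. Hence it approximates the likelihood in $L^1$.

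This weight shifts the mean of $g$ to $X/n$. By Step 1, the finite-dimensional distributions of $(J\sigma(t))_1$ therefore converge to those of
$$\eta(t)+\beta_0\mu(t)+\int_0^tK(t,s)x(s)\,ds.$$
They determine the joint moments of the bounded factors in (4.2). So $(\sigma_1,h_1)$ converges to the single-spin process. By exchangeability and the Riemann sums of Step 1, $(C,R)$ is self-consistent.

*Step 3: uniqueness.* For two self-consistent pairs, let $\Delta$ denote differences, and put
$$\mathfrak d(t)=|\Delta\mu(t)|+\int_0^t(|\Delta C|+|\Delta K|)(t,s)\,ds.$$
Interpolate linearly between the pairs in (4.2), and use Gaussian interpolation for $\eta$.

Suppose $x$ has $N$ jumps. The first two derivatives of $\Lambda$ in $h$ are dominated by $\mathrm{const}^{N+1}$ times tensor powers of Lebesgue measure plus the counting measure of the jumps. Since $\Delta C$ vanishes on the diagonal, averaging over the Poisson jump times gives
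$$|\Delta C(t,s)|\lesssim\int_0^t\mathfrak d.$$
The same argument applies to the derivative of $\Lambda$ in any direction $f$ with $|f|\le1$. It bounds $\int_0^t|\Delta R(t,s)|ds$ in the same way. Gronwall's inequality gives $\mathfrak d=0$. So the full sequence converges.

*Step 4: the Gibbs initial law.* Let $Z_n$ be the partition function at $\beta_0$. The true law of $(J,\sigma(0))$ has density $\mathbb EZ_n/Z_n$ with respect to $\pi_{\beta_0}$.

For $\beta_0\le1$ we have $n^{-1}(\mathbb E\log Z_n-\log\mathbb EZ_n)\to0$. This is proved in [ALR] for $\beta_0<1$, and extends to $\beta_0=1$ by continuity. By Gaussian concentration, for every $\delta>0$ the density is at most $e^{\delta n}$ outside an event of exponentially small probability.

The exponential bounds of Step 1 therefore carry over to the true law, for gauge-invariant observables. The Borel–Cantelli lemma gives almost sure convergence of $C_n(t,s)$ and $\int_0^sR_n(t,v)dv$ at rational times. Lemma 4.2(b) completes the proof. ∎
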